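\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{cor*}[thm*]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark*}[thm*]{Remark}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\newtheorem{deef*}[thm*]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tra}{\mathrm{tr}}

\title[Weyl laws for nondifferentiable contact structures]{Weyl laws for nondifferentiable contact structures: From Weierstrass functions to Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvalues of sub-Laplacians of plane fields that are too rough to have a Lie bracket. The main example is the sum of the stable and unstable bundles of a volume preserving Anosov flow on a closed $3$-manifold. Unless this plane field is smooth, we prove that the spectrum is discrete and that $N(\lambda)\sim C\lambda^2\log\log\lambda/\sqrt{\log\lambda}$. The rate is the same for all such flows, and $C$ is given explicitly by the entropy, a dynamical variance and a volume. It follows that the spectrum decides whether the flow is contact. We also prove a sharp subelliptic estimate and a Connes type trace formula on a Lorentz ideal. Plane fields built from Weierstrass functions realize every spectral dimension between $3$ and $4$ and produce non-measurable operators.
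\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed $3$-manifold and $H\subseteq TM$ a smooth contact structure with a smooth metric. The number of eigenvalues of the sub-Laplacian below $\lambda$ satisfies
\begin{equation}
\label{classical}
N(\lambda)=\frac{\mathrm{Popp}(M)}{32}\,\lambda^2+o(\lambda^2),\quad\mbox{as $\lambda\to\infty$},
\end{equation}
see \cite{metivier,cht1}. If $H$ has a local orthonormal frame $\partial_{w_j}-A_j(w)\partial_z$, $j=1,2$, the Popp volume is $|B|^{-1}\rd w\,\rd z$, where $B=\partial_1A_2-\partial_2A_1$ is the curvature.

In this article the curvature is a distribution rather than a function, so the right hand side of \eqref{classical} has no meaning. Plane fields of this kind are the rule in hyperbolic dynamics. A volume preserving Anosov flow in dimension three carries the canonical plane field $E^s\oplus E^u$, which is Zygmund regular and, apart from rigid cases, not Lipschitz \cite{fh}. We find the Weyl law that replaces \eqref{classical} for all of these plane fields.

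The mechanism is the following. Averaged over a square of side $r$, the curvature is an ergodic integral of length comparable to $\log(1/r)$. It is therefore nearly Gaussian, with variance comparable to $\log(1/r)$. At the scale $r=\lambda^{-1/2}$ this reduces \eqref{classical} by a factor $\sqrt{\log\lambda}$. The function $1/|B|$ just fails to be integrable for a Gaussian law. A uniform nonintegrability property cuts the divergence off at $|B|\approx1$, and this leaves a factor $\log\log\lambda$.

\subsection{Singularities and Dixmier traces on contact manifolds}

Gimperlein and Goffeng \cite{gg} studied commutators with H\"older functions, whose spectral asymptotics comes from the singularities of the function. They computed Dixmier traces in the absence of a Weyl law and obtained non-measurable operators from Weierstrass series on the circle. In their work on contact manifolds the contact structure is smooth. Here the singularities are placed in the contact structure itself. The link with \cite{gg} is concrete: the invariant $1$-form of an Anosov flow is a Weierstrass series, see \eqref{series}.

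Throughout, $M$ is closed, connected, oriented and of dimension three, and $X$ is a smooth nowhere vanishing vector field with flow $\varphi_t$.

\begin{deef*}[Invariant plane fields and sub-Laplacians]
Let $\theta$ be a continuous $1$-form with $\theta(X)=1$ and $\varphi_t^*\theta=\theta$, and put $H:=\ker\theta$. Given a continuous metric $g$ on $H$ and a continuous positive density $m$ on $M$, set
$$q(u):=\int_M\big|\rd u|_H\big|_g^2\,\rd m,\quad u\in C^\infty(M).$$
The sub-Laplacian $\Delta_H$ is the self-adjoint operator on $L^2(M,m)$ defined by the closure of $q$. We write $N(\lambda)\leq\infty$ for the rank of its spectral projection onto $[0,\lambda)$.
\end{deef*}

In a flow box with coordinates $(w,z)$ and $X=\partial_z$, we have $\theta=\rd z+A$ for a continuous $1$-form $A=A_1(w)\rd w_1+A_2(w)\rd w_2$. The vector fields
$$Y_j:=\partial_{w_j}-A_j(w)\partial_z,\quad j=1,2,$$
span $H$ and are skew-symmetric for Lebesgue measure. Hence $q$ is closable.

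For an Anosov flow we always take $H=E^s\oplus E^u$. The splitting of $TM/\R X$ into its stable and unstable line bundles is of class $C^{1+\alpha}$ for some $\alpha>0$, see \cite{hk,hasselblatt}. Choose a smooth $1$-form $\theta_0$ with $\theta_0(X)=1$. The Lie derivative $\beta:=\mathcal{L}_X\theta_0$ annihilates $X$. It therefore splits as $\beta=\beta_s+\beta_u$, with $C^{1+\alpha}$-forms $\beta_s$ vanishing on $\R X\oplus E^u$ and $\beta_u$ vanishing on $\R X\oplus E^s$.

\begin{deef*}[Invariants of the flow]
\label{invariants}
Suppose that the Anosov flow preserves a smooth volume form $\mu$ of total mass $1$, and put $\Omega:=\iota_X\mu$. Define $K\in C^\alpha(M)$ by $\rd\beta_s|_H=K\,\Omega|_H$, and set
$$\sigma^2:=\lim_{T\to\infty}\frac1T\int_M\Big(\int_0^TK\circ\varphi_t\,\rd t\Big)^2\rd\mu.$$
Let $\chi$ be the positive Lyapunov exponent of $\mu$, which equals its entropy. If $a\,\Omega|_H$ is the area form of $g$, we set $\nu:=a^2\mu$.
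\end{deef*}

The function $K$ has mean zero (Lemma \ref{rigidity}), so the limit exists. Its ergodic integrals play the role of the longitudinal KAM-cocycle of Foulon and Hasselblatt \cite{fh}.

\subsection{Main results}

The central result of the paper is the following Weyl law.

\begin{thm*}
\label{main}
Let $\varphi_t$ be a smooth volume preserving Anosov flow on $M$ for which $H=E^s\oplus E^u$ is not smooth. Then $\sigma>0$, and for all continuous $g$ and $m$:
\begin{enumerate}
\item[a)] $\|u\|_{H^{1/2}(M)}^2\leq C\big(q(u)+\|u\|_{L^2}^2\big)$ for $u\in C^\infty(M)$, so $\Delta_H$ has compact resolvent;
\item[b)] as $\lambda\to\infty$,
$$N(\lambda)\sim\frac{\nu(M)}{32\,\sigma}\sqrt{\frac{\chi}{2\pi}}\;\,\frac{\lambda^2\log\log\lambda}{\sqrt{\log\lambda}}.$$
\end{enumerate}
\end{thm*}

Part a) is H\"ormander's estimate with the exponent of the smooth contact case. By part b) it is sharp, since an $H^s$-estimate for $s>1/2$ in the $z$-direction would give $N(\lambda)=O(\lambda^{1+1/(2s)})$. Part b) also shows that $\sigma$ does not depend on $\theta_0$.

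The theorem applies, for instance, to every Anosov magnetic flow on a closed oriented surface, except geodesic flows and flows with constant field and constant curvature, by \cite{dp}.

The usual Dixmier traces of $(1+\Delta_H)^{-2}$ vanish by Theorem \ref{main}. The noncommutative integral lives on a smaller ideal. Put $\psi(n):=\sqrt{\log n}\,\log\log n$, and let $\mathcal{M}_\psi$ be the Lorentz ideal of compact operators whose singular values satisfy $\sum_{k<n}s_k(T)=O(\psi(n))$. A dilation invariant extended limit $\omega$ defines a positive trace on $\mathcal{M}_\psi$ by $\tra_{\omega,\psi}(T):=\lim_{n\to\omega}\psi(n)^{-1}\sum_{k<n}s_k(T)$ for $T\geq0$, see \cite{lsz}.

\begin{cor*}
\label{trace}
In the setting of Theorem \ref{main}, let $(e_k)$ be an orthonormal basis of eigenfunctions with eigenvalues $\lambda_k$. For $f\in C(M)$ and every $\omega$,
\begin{align}
\label{localweyl}
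\lim_{\lambda\to\infty}\frac{1}{N(\lambda)}\sum_{\lambda_k<\lambda}\langle fe_k,e_k\rangle&=\frac{1}{\nu(M)}\int_Mf\,\rd\nu,\\
\label{connes}
\tra_{\omega,\psi}\big(f(1+\Delta_H)^{-2}\big)&=\frac{1}{16\,\sigma}\sqrt{\frac{\chi}{\pi}}\int_Mf\,\rd\nu.
\end{align}
\end{cor*}

The order of growth of $N(\lambda)$ does not depend on $g$ or $m$, and it carries dynamical information.

\begin{thm*}
\label{hearing}
For a smooth transitive Anosov flow on $M$, exactly one of the following holds.
\begin{enumerate}
\item[a)] The flow preserves a smooth volume, $\theta$ is smooth and closed, and $N(\lambda)=\infty$ for large $\lambda$.
\item[b)] The form $\theta$ is a smooth contact form, and $N(\lambda)\asymp\lambda^2$.
\item[c)] The flow preserves a smooth volume, $H$ is not smooth, and $N(\lambda)\asymp\lambda^2\log\log\lambda/\sqrt{\log\lambda}$.
\item[d)] The flow preserves no smooth volume, and $\liminf\lambda^{-2}N(\lambda)>0$.
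\end{enumerate}
In particular, $N(\lambda)=o(\lambda^2)$ characterizes case c), and a volume preserving Anosov flow is contact if and only if $N(\lambda)\asymp\lambda^2$.
\end{thm*}

Below the Zygmund class, the exponent in the Weyl law changes as well. For $\alpha\in(0,1)$ and a positive sequence $(c_n)$ with $c_{n+1}/c_n\to1$, consider the generalized Weierstrass function
$$W(x):=\sum_{n\geq0}2^{-\alpha n}c_n\cos(2^nx).$$

\begin{thm*}
\label{weierstrass}
On $(\R/2\pi\Z)^3$, let $\theta=\rd z+W(w_1)\rd w_2$, let $Y_1,Y_2$ be orthonormal and let $m$ be Lebesgue measure. For all large $\lambda$,
$$N(\lambda)\asymp\frac{\lambda^{(3+\alpha)/2}}{c_{n(\lambda)}},\quad n(\lambda):=\lfloor\log_4\lambda\rfloor,$$
with constants depending only on $\alpha$. For suitable $(c_n)$, bounded above and below, the operator $(1+\Delta_H)^{-(3+\alpha)/2}\in\mathcal{L}^{1,\infty}$ is not measurable.
\end{thm*}

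\begin{remark*}
In case d) of Theorem \ref{hearing} we prove only the lower bound. The exact asymptotics for dissipative flows, and for Anosov flows in higher dimensions, is left open.
\end{remark*}

\subsection{Spectral asymptotics of nonsmooth plane fields}

For smooth distributions, Weyl laws go back to M\'etivier \cite{metivier} and to the two-sided estimates of Fefferman and Phong, see \cite{fefferman}. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{cht1,cht2} treat the contact case and singular structures. For example, zeros of the curvature along a surface give the larger rate $\lambda^2\log\lambda$ of the Martinet case. Dixmier traces for Weyl laws with logarithmic factors are developed in \cite{pongetian}.

Hörmander's theory has been extended to nonsmooth vector fields whose commutators still exist as functions, see \cite{bbp,mm}. For H\"older distributions, the results we know concern the Carnot--Carath\'eodory distance and Poincar\'e inequalities \cite{simic,tureli,ebld}. The structures of non-integer dimension of Eriksson-Bique and Le Donne \cite{ebld} are close to those in Theorem \ref{weierstrass}. For Ruelle resonances, Faure and Tsujii \cite{ft} proved a fractal upper bound in terms of the H\"older exponent of $\theta$. We are not aware of an earlier Weyl law for a plane field that is not Lipschitz.

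Several ideas below come from elsewhere. The Zygmund regularity of $\theta$ and the rigidity in Lemma \ref{rigidity} are due to Foulon and Hasselblatt \cite{fh}, following Hurder and Katok \cite{hk}. We reprove them because we need the curvature at each scale. Proposition \ref{uni} is in the spirit of the nonintegrability dichotomy of Tsujii and Zhang \cite{tz}. The reduction to constant magnetic fields follows \cite{cdv}, and stopping time decompositions for eigenvalue counts are as in \cite{fefferman}. The analogy between difference quotients of Zygmund functions and random walks is familiar from Makarov's work \cite{makarov}.

\subsection*{Contents of the paper}

Section \ref{sec:counts} counts eigenvalues for rough plane fields and involves no dynamics. Section \ref{sec:weier} applies it to Weierstrass functions. Section \ref{sec:anosov} identifies the curvature of an Anosov flow at each scale and proves uniform nonintegrability. Section \ref{sec:clt} determines the distribution of that curvature. Theorem \ref{main}, Corollary \ref{trace} and Theorem \ref{hearing} are proved in Section \ref{sec:proofs}.

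\section{Eigenvalue counts for rough plane fields}
\label{sec:counts}

Fourier expansion in $z$ turns a sub-Laplacian on a flow box into a family of magnetic Laplacians. In this section we count their eigenvalues without differentiating the potential.

\subsection{Flux functions}

All squares are parallel to the axes, and $r_S$ denotes the side of $S$. Let $A$ be a continuous real $1$-form on a closed square $D\subseteq\R^2$. For a square $S\subseteq D$ put
$$d_2(S):=\inf_f\|A-\rd f\|_{L^2(S)},\qquad d_\infty(S):=r_S\inf_f\|A-\rd f\|_{L^\infty(S)},$$
where $f$ runs over $C^1(S,\R)$. Note that $d_2\leq d_\infty$.

\begin{deef}
A positive function $\Phi$ on the squares $S\subseteq D$ is a \emph{flux function} for $A$, with constant $C_0\geq1$, if
$$C_0^{-1}\Phi(S)\leq d_2(S),\qquad d_\infty(S)\leq C_0\Phi(S),\qquad C_0^{-1}\leq\Phi(S)/\Phi(S')\leq C_0$$
for all $S$ and all squares $S'\subseteq S$ of half the side.
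\end{deef}

Since $A$ is bounded, $\Phi(S)\to0$ uniformly as $r_S\to0$. For $\zeta\in\R$ consider the form $\|(\nabla-i\zeta A)v\|_{L^2(S)}^2$. Let $n^-(S,\zeta,L)$ and $n^+(S,\zeta,L)$ be the numbers of its Dirichlet and Neumann eigenvalues below $L^2r_S^{-2}$. Let $e(S,\zeta)$ be the lowest Neumann eigenvalue.

We use two elementary facts repeatedly. Adding $\rd f$ to $A$ does not change the eigenvalues. By the min-max principle, changing the magnetic potential by $P$ changes the square root of each eigenvalue by at most $\|P\|_{L^\infty}$.

\begin{prop}
\label{ground}
Let $\Phi$ be a flux function for $A$ with constant $C_0$.
\begin{enumerate}
\item[a)] For each $L\geq1$ there is $C_L$, depending only on $L$ and $C_0$, such that $n^+(S,\zeta,L)\leq C_L$ for all $\zeta$, and $n^+(S,\zeta,L)=0$ if $|\zeta|\Phi(S)>C_L$.
\item[b)] If $|\zeta|\Phi(S)\leq1$, then $n^-(S,\zeta,5+2C_0)\geq1$.
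\item[c)] If $\Phi(S)\gtrsim r_S^2$ for all $S$, then $e(D,\zeta)\gtrsim|\zeta|$ for large $|\zeta|$.
\end{enumerate}
\end{prop}

\begin{proof}
Change gauge and rescale $S$ to the unit square. The potential becomes a form $P$ with
$$\|P\|_{L^\infty}\leq\eta:=2C_0|\zeta|\Phi(S),\qquad\inf_f\|P-\rd f\|_{L^2}\geq\frac{\eta}{2C_0^2}.$$
The first bound proves b), because the lowest Dirichlet eigenvalue of the unit square is $2\pi^2<25$. It also bounds $n^+$ when $|\zeta|\Phi(S)$ is bounded.

Suppose now that $\eta\leq1/(8C_0^2)$. Let $v$ be a normalized Neumann ground state for $P$, with energy $e$. Testing with constants gives $\sqrt e\leq\eta$, hence $\|\nabla v\|\leq2\eta$. Write $v=v_0+v'$, where $v_0$ is the mean of $v$. The Poincar\'e inequality gives $\|v'\|\leq\eta$. After multiplying $v$ by a phase we have $v_0\geq1/2$. Therefore
$$\sqrt e\geq\|\nabla v-iv_0P\|-\eta\|v'\|\geq\|\nabla\,\mathrm{Im}\,v-v_0P\|-\eta^2\geq\frac{\eta}{4C_0^2}-\eta^2\geq\frac{\eta}{8C_0^2}.$$
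Thus there are $\delta,c>0$, depending only on $C_0$, such that
\begin{equation}
\label{smallfield}
\delta/C_0\leq|\zeta|\Phi(S)\leq\delta\quad\Longrightarrow\quad e(S,\zeta)\geq c\,r_S^{-2}.
\end{equation}

If $|\zeta|\Phi(S)>\delta$, the maximal dyadic subsquares $S'\subseteq S$ with $|\zeta|\Phi(S')\leq\delta$ form a finite partition of $S$. Each of them satisfies the hypothesis of \eqref{smallfield}. Neumann bracketing gives $e(S,\zeta)\geq c\min_{S'}r_{S'}^{-2}$.

If $e(S,\zeta)<L^2r_S^{-2}$, then some $S'$ has $r_{S'}\geq\sqrt c\,r_S/L$. It lies a bounded number of generations below $S$, so $|\zeta|\Phi(S)\leq C_L$. This proves a). Under the hypothesis of c), every $S'$ has $|\zeta|r_{S'}^2\lesssim1$, which proves c).
\end{proof}

Let $N_h(D,\lambda)$ be the counting function of the form $\|Y_1u\|^2+\|Y_2u\|^2$ on $D\times\R/h\Z$, with Dirichlet conditions on $\partial D$. Cut $D$ into a grid of squares $S$ of side $r$. Fourier expansion in $z$ and bracketing give
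\begin{equation}
\label{bracket}
\sum_S\sum_{\zeta\in\frac{2\pi}{h}\Z}n^-(S,\zeta,r\sqrt\lambda)\leq N_h(D,\lambda)\leq\sum_S\sum_{\zeta\in\frac{2\pi}{h}\Z}n^+(S,\zeta,r\sqrt\lambda).
\end{equation}

\subsection{Zygmund potentials}

Let $A_0:=\frac12(w_1\rd w_2-w_2\rd w_1)$ be the potential of the unit constant field. It has the flux function $r_S^2$.

\begin{deef}
We call $A$ a \emph{Zygmund potential with curvature $b$} if $b$ is a real function on squares and, for some $C_1$ and all $S\subseteq D$,
\begin{equation}
\label{zygmund}
\inf_f\|A-b(S)A_0-\rd f\|_{L^\infty(S)}\leq C_1r_S.
\end{equation}
We call $A$ \emph{uniformly nonintegrable} if $d_2(S)\gtrsim r_S^2$ for all $S\subseteq D$.
\end{deef}

The $L^2(S)$-distance from $A_0$ to the exact forms is a constant multiple of $r_S^2$. Hence \eqref{zygmund} determines $b(S)$ up to $O(1)$, and
\begin{equation}
\label{bbound}
|b(S)|\lesssim1+r_S^{-2}d_2(S).
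\end{equation}
For the same reason $b(S)-b(S')=O(1)$ when $S'\subseteq S$ has half the side, and so $|b(S)|\lesssim1+|\log r_S|$. If $A$ is also uniformly nonintegrable, it follows that
\begin{equation}
\label{zygflux}
\Phi(S)=r_S^2\,(1+|b(S)|)
\end{equation}
is a flux function for $A$.

\begin{prop}
\label{boxweyl}
Let $A$ be a uniformly nonintegrable Zygmund potential with curvature $b$. Let $\kappa(r)>0$ be slowly varying as $r\to0$. Suppose that the grids of mesh $r\to0$ in $D$ satisfy
$$\sum_S\frac{r^2}{1+|b(S)|}\sim|D|\,\kappa(r),\qquad\sum_{S:\,|b(S)|\leq b_0}r^2=o(\kappa(r))\quad\mbox{for every $b_0$}.$$
Then $N_h(D,\lambda)\sim\frac{1}{32}\,h\,|D|\,\lambda^2\kappa(\lambda^{-1/2})$ for every $h>0$.
\end{prop}

\begin{proof}
\emph{The constant field.} Let $n_0^\pm(s,L)$ count the eigenvalues below $L^2$ for the potential $sA_0$ on the unit square centred at $0$. Put $I^\pm(L):=\int_\R n_0^\pm(s,L)\,\rd s$. We claim that
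\begin{equation}
\label{landau}
I^\pm(L)\sim\frac{\pi}{16}L^4,\quad\mbox{as $L\to\infty$}.
\end{equation}
By scaling, $n_0^\pm(L^2u,L)$ counts the eigenvalues below $1$ for the field $u$ on a square of side $L$. The integrated density of states of the Landau Hamiltonian is the same for both boundary conditions \cite{hlmw}. Hence, for almost every $u$,
$$L^{-2}n_0^\pm(L^2u,L)\to\frac{|u|}{2\pi}\,\#\{k\geq0:(2k+1)|u|<1\}.$$
Cut the large square into squares of side between $1$ and $2$. Proposition \ref{ground} a) then shows that the left hand side is bounded, with bounded support in $u$, uniformly in $L$. Dominated convergence gives $L^{-4}I^\pm(L)\to\frac1{2\pi}\sum_k(2k+1)^{-2}=\frac{\pi}{16}$.

\emph{Squares of large curvature.} Fix $L\geq2$. For large $\lambda$ choose a grid with $L\leq r\sqrt\lambda\leq L+1$. Let $b=b(S)$ satisfy $|b|>b_0$, and put $s:=\zeta r^2b$. After a gauge change and rescaling, the potential on $S$ is $sA_0+P$ with $\|P\|_{L^\infty}\leq2C_1|s|/b_0$. As $\zeta$ varies, $s$ runs over a lattice of mesh $\epsilon_S=2\pi r^2|b|/h$, and $\epsilon_S\to0$ uniformly as $r\to0$.

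By Proposition \ref{ground} a) and \eqref{zygflux}, there is $R_L$ such that both $n^+(S,\zeta,L+1)$ and $n_0^+(s,L)$ vanish for $|s|>R_L$. Take $b_0\geq4C_1(R_L+1)$, and take $r$ so small that $\epsilon_S\leq1/2$. Then, whenever $|s'-s|\leq\epsilon_S$,
$$n_0^-(s',L-1)\leq n^-(S,\zeta,L),\qquad n^+(S,\zeta,L+1)\leq n_0^+(s',L+2).$$
Indeed, for $|s|\leq R_L+1$ the two potentials differ by at most $1$, and otherwise the left hand sides vanish. Integrating in $s'$, we obtain
$$\frac{h\,I^-(L-1)}{2\pi r^2|b|}\leq\sum_\zeta n^-(S,\zeta,L),\qquad\sum_\zeta n^+(S,\zeta,L+1)\leq\frac{h\,I^+(L+2)}{2\pi r^2|b|}.$$

\emph{The remaining squares.} For every square, Proposition \ref{ground} a) and \eqref{zygflux} give $\sum_\zeta n^+(S,\zeta,L+1)\lesssim_Lr^{-2}$. By hypothesis, the squares with $|b(S)|\leq b_0$ therefore contribute $o(r^{-4}\kappa(r))$ to \eqref{bracket}.

Sum over $S$, let $\lambda\to\infty$ and then $b_0\to\infty$. All limit points of the quotient $N_h(D,\lambda)/(h|D|\lambda^2\kappa(\lambda^{-1/2}))$ lie between
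$$\frac{I^-(L-1)}{2\pi(L+1)^4}\quad\mbox{and}\quad\frac{I^+(L+2)}{2\pi L^4}.$$
Both bounds tend to $1/32$ by \eqref{landau}.
\end{proof}

\subsection{Localization}

Suppose that $X$ preserves a smooth volume form $\mu$, and define $\nu$ as in Definition \ref{invariants}. A \emph{volume box} is a flow box $D\times I$, with $D$ a square and $I$ an interval, whose coordinates extend to a neighborhood of its closure and satisfy $\mu=\rd z\wedge\rd w_1\wedge\rd w_2$.

\begin{prop}
\label{localization}
Let $\Psi$ be regularly varying of index $2$. Suppose that $N_h(D,\lambda)\sim h|D|\Psi(\lambda)$ for every small volume box $D\times I$ and every $h>0$. Then $N(\lambda)\sim\nu(M)\Psi(\lambda)$.
\end{prop}

\begin{proof}
For open $U\subseteq M$, let $N_U(\lambda)$ be the maximal dimension of a subspace of $C_c^\infty(U)$ on which $q(u)<\lambda\|u\|^2$ for $u\neq0$. This count is superadditive over disjoint sets. If $\phi_j\in C_c^\infty(U_j)$ are finitely many real functions with $\sum\phi_j^2=1$, then
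\begin{equation}
\label{ims}
\sum_jq(\phi_ju)=q(u)+\sum_j\int\big|\rd\phi_j|_H\big|_g^2\,|u|^2\,\rd m\leq q(u)+C\|u\|^2.
\end{equation}
Hence $N(\lambda)\leq\sum_jN_{U_j}(\lambda+C)$.

First consider the model form $\|Y_1u\|^2+\|Y_2u\|^2$ on the interior of a volume box with $|I|=h$. Denote its Dirichlet counting function by $N'(\lambda)$. Clearly $N'(\lambda)\leq N_h(D,\lambda)$. Cover $\R/h\Z$ by the interior of $I$ and an interval of length $\epsilon$, and apply \eqref{ims} with cutoffs depending only on $z$. This gives
$$N_h(D,\lambda)\leq N'(\lambda+C_\epsilon)+N_\epsilon(D,\lambda+C_\epsilon).$$
As $\epsilon$ is arbitrary, $N'(\lambda)\sim\mu(D\times I)\Psi(\lambda)$.

Near any $x\in M$, a linear change of $w$ with determinant $1$ achieves $g(Y_i,Y_j)=a(x)\delta_{ij}$ at $x$. On a small neighborhood, $q(u)/\|u\|^2$ is then within a factor $1+\epsilon$ of $a(x)^{-1}$ times the Rayleigh quotient of the model form. For every open box $U$ in this chart, all limit points of $N_U(\lambda)/\Psi(\lambda)$ are therefore $(1+O(\epsilon))\nu(U)$.

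Cut $M$ into finitely many pieces with boundaries of measure zero, each relatively compact in such a chart. Approximate the pieces by grids from inside and from outside. This gives disjoint boxes of total $\nu$-measure at least $\nu(M)-\epsilon$, and a finite cover of $M$ by boxes of total $\nu$-measure at most $\nu(M)+\epsilon$. Superadditivity and \eqref{ims} finish the proof.
\end{proof}

\section{Weierstrass plane fields and non-measurability}
\label{sec:weier}

For a lacunary series, the flux function can be read off from the coefficients.

\begin{proof}[Proof of Theorem \ref{weierstrass}]
For a square $S$ of side $r$ put $n:=\lfloor\log_2(1/r)\rfloor$. We show that $\Phi(S):=c_nr^{1+\alpha}$ is a flux function for $A=W(w_1)\rd w_2$ on every sufficiently small square, with a constant depending only on $\alpha$. The condition on squares of half the side follows from $c_{n+1}/c_n\to1$. The same hypothesis shows that, for large $n$, the oscillation of $W$ on an interval of length $r$ is at most
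$$\sum_{k\leq n}c_k2^{(1-\alpha)k}r+2\sum_{k>n}c_k2^{-\alpha k}\lesssim c_nr^\alpha.$$
Hence $d_\infty(S)\lesssim\Phi(S)$.

For the lower bound, fix $\phi\in C_c^\infty(0,1)$ with integral $1$. Let $\phi_1(w_1)$ and $\phi_2(w_2)$ be its translates and dilates adapted to the sides of $S$, each with integral $r$. Let $j=n+p$, with $p$ to be chosen, and put $F:=\e^{-i2^jw_1}\phi_1\phi_2$. Since $\rd A=W'\rd w_1\wedge\rd w_2$ as a distribution, integration by parts gives
$$|\langle W',F\rangle|\leq d_2(S)\,\|\nabla F\|_{L^2}\lesssim2^pd_2(S).$$
The frequency $2^j$ of $W'$ contributes a term of modulus $\frac12r^2c_j2^{(1-\alpha)j}$ to the left hand side. Every other frequency $\pm2^k$ contributes $O\big(r^2c_k2^{(1-\alpha)k}(r2^{\max(j,k)})^{-2}\big)$, by the decay of $\hat\phi$. These errors sum to $O(2^{-2p}r^2c_j2^{(1-\alpha)j})$. A large $p=p(\alpha)$ thus gives $d_2(S)\gtrsim\Phi(S)$.

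The bracketing \eqref{bracket} holds equally on the torus. Choose a grid for which $r\sqrt\lambda$ lies between $5+2C_0$ and twice that number. By Proposition \ref{ground} a) and b),
$$N(\lambda)\asymp\sum_S\Phi(S)^{-1}\asymp\lambda^{(3+\alpha)/2}/c_{n(\lambda)}.$$

Summation by parts now gives, for $(c_n)$ bounded above and below and large $\lambda$,
$$\frac{1}{\log N(\lambda)}\sum_{\lambda_k<\lambda}(1+\lambda_k)^{-(3+\alpha)/2}\asymp\frac1{n(\lambda)}\sum_{n\leq n(\lambda)}\frac1{c_n},$$
again with constants depending only on $\alpha$. Let $c_n\in[1,C]$ vary slowly and equal $1$ and $C$ alternately on intervals $[n_j,jn_j]$, where $n_j$ grows rapidly. For large $C=C(\alpha)$ the left hand side has no limit, so the Dixmier trace depends on the extended limit.
\end{proof}

\section{The curvature of an Anosov flow}
\label{sec:anosov}

We now verify the geometric hypotheses of Proposition \ref{boxweyl} for Anosov flows. Standard facts about hyperbolic flows are taken from \cite{fisher}. In particular, a volume preserving Anosov flow is ergodic and transitive.

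\subsection{The invariant form as a Weierstrass series}

In this subsection the flow need not preserve a volume, unless we say so. Fix a smooth metric on $TM/\R X$. For $t\in\R$, let $J_t^s(x)$ and $J_t^u(x)$ be the norms of $\rd\varphi_t$ on the stable and unstable lines at $x$. Then
$$J_t^{s}=\exp\int_0^tc^{s}\circ\varphi_{t'}\,\rd t',\qquad J_t^{u}=\exp\int_0^tc^{u}\circ\varphi_{t'}\,\rd t'.$$
Here $c^s,c^u\in C^{1+\alpha}(M)$, because they are smooth functions of the respective lines. We put $G_t:=J_t^sJ_t^u$. If the flow preserves a volume, then $G_t\asymp1$.

The invariant form is given by
\begin{equation}
\label{series}
\theta=\theta_0+\int_0^\infty\varphi_t^*\beta_s\,\rd t-\int_0^\infty\varphi_{-t}^*\beta_u\,\rd t.
\end{equation}
Indeed, the right hand side is $1$ on $X$. For $v\in E^s$ the second integral vanishes on $v$, and the first equals $\int_0^\infty\frac{\rd}{\rd t}\theta_0(\rd\varphi_tv)\,\rd t=-\theta_0(v)$. The case $v\in E^u$ is symmetric.

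\begin{lem}
\label{terms}
Fix $C>0$. Let $t\geq0$, and let $y,y'$ lie in a coordinate ball about $x$ of radius at most $C/J_t^u(x)$. Then $J_t^s(y)\asymp J_t^s(x)$, and $F_t:=\varphi_t^*\beta_s$ satisfies
$$|F_t(y)|\lesssim J_t^s(x),\qquad|\nabla F_t(y)|\lesssim G_t(x),$$
$$|\nabla F_t(y)-\nabla F_t(y')|\lesssim G_t(x)\big(J_t^u(x)|y-y'|\big)^\alpha.$$
The analogous statement holds for $\varphi_{-t}^*\beta_u$.
\end{lem}

\begin{proof}
Passing to a double cover, we may orient the stable line bundle. Let $\eta$ be the $C^{1+\alpha}$-form that vanishes on $\R X\oplus E^u$ and equals $1$ on the positive unit stable vector. Write $\beta_s=p\,\eta$. Then $F_t=(p\circ\varphi_t)\,J_t^s\,\eta$.

On the ball in question, bounded distortion gives $\|\rd\varphi_{t'}\|\lesssim J_{t'}^u(x)$ for $0\leq t'\leq t$. Writing $\varphi_{t'}$ as a composition of maps of time at most one, the chain rule gives
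$$\|\rd^2\varphi_{t'}\|\lesssim\sum_{0\leq j\leq t'}\frac{J_{t'}^u(x)}{J_j^u(x)}J_j^u(x)^2\lesssim J_{t'}^u(x)^2.$$
Dilate the ball by the factor $J_t^u(x)$. For $f\in C^{1+\alpha}(M)$, the gradient of $f\circ\varphi_{t'}$ in the new coordinates has $C^\alpha$-norm $\lesssim J_{t'}^u(x)/J_t^u(x)\lesssim\e^{-c(t-t')}$. Apply this to $f=p$ with $t'=t$. Apply it also to $f=c^s$ and integrate over $t'$. We find that $p\circ\varphi_t$ and $\log(J_t^s/J_t^s(x))$ are bounded in $C^{1+\alpha}$ in the dilated coordinates. The lemma follows by scaling back.
\end{proof}

For $0<r<1$, let $T_+=T_+(x,r)$ and $T_-=T_-(x,r)$ be the first positive times with $J^u_{T_+}(x)=1/r$ and $J^s_{-T_-}(x)=1/r$. With these times frozen at $x$, truncate \eqref{series}:
$$\theta^r:=\theta_0+\int_0^{T_+}\varphi_t^*\beta_s\,\rd t-\int_0^{T_-}\varphi_{-t}^*\beta_u\,\rd t.$$
By Lemma \ref{terms} and exponential contraction, on a ball of radius $O(r)$ about $x$ we have
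\begin{equation}
\label{truncation}
|\theta-\theta^r|\lesssim r\big(G_{T_+}(x)+G_{-T_-}(x)\big),\qquad|\nabla\theta^r|\lesssim1+\int_{-T_-}^{T_+}G_t(x)\,\rd t.
\end{equation}
In the volume preserving case we define the \emph{curvature at scale $r$} by
$$B(x,r):=\int_{-T_-(x,r)}^{T_+(x,r)}K(\varphi_tx)\,\rd t.$$

\begin{prop}
\label{curvature}
Suppose that the flow preserves $\mu$. In a small volume box $D\times I$, the form $A$ is a Zygmund potential. Its curvature satisfies $b(S)=B(x,r_S)+O(1)$ for all $x\in S\times I$.
\end{prop}

\begin{proof}
Let $r=r_S$ and $x\in S\times I$. Since $G_t\asymp1$, we have $|\theta-\theta^r|\lesssim r$ within distance $O(r)$ of $x$. By Lemma \ref{terms}, the oscillation of $\nabla\theta^r$ there is at most a constant times
$$1+\int_0^{T_+}\big(rJ_t^u(x)\big)^\alpha\rd t+\int_0^{T_-}\big(rJ_{-t}^s(x)\big)^\alpha\rd t\lesssim1.$$
Hence $\theta$ is within $O(r)$ of the first order Taylor polynomial of $\theta^r$ at $x$. The restriction of $\theta$ to a slice $z=\mathrm{const}$ is $A$. An affine $1$-form in the plane is a multiple of $A_0$ plus an exact form. Thus \eqref{zygmund} holds with $b=\rd\theta^r_x(\partial_{w_1},\partial_{w_2})$.

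Since $\theta^r(X)=1$, we have
$$\iota_X\rd\theta^r=\mathcal{L}_X\theta^r=\varphi_{T_+}^*\beta_s+\varphi_{-T_-}^*\beta_u=O(r)$$
at $x$. Therefore $b=\rd\theta^r_x(Y_1,Y_2)+O(r)$. Define $k_0$ and $K'$ by $\rd\theta_0|_H=k_0\Omega|_H$ and $\rd\beta_u|_H=K'\Omega|_H$. The invariance of $H$ and $\Omega$, together with $\Omega(Y_1,Y_2)=1$, gives
$$\rd\theta^r_x(Y_1,Y_2)=k_0(x)+\int_0^{T_+}K(\varphi_tx)\,\rd t-\int_0^{T_-}K'(\varphi_{-t}x)\,\rd t.$$
Finally $\rd\beta=\mathcal{L}_X\rd\theta_0$, so $K+K'$ is the derivative of the bounded function $k_0$ along the flow. The right hand side is therefore $B(x,r)+O(1)$. As \eqref{zygmund} determines $b(S)$ up to $O(1)$, the claim holds for all $x\in S\times I$ simultaneously.
\end{proof}

\subsection{Rigidity and uniform nonintegrability}

For the rest of this section and in Section \ref{sec:clt}, the flow preserves $\mu$.

\begin{lem}[cf. \cite{fh}]
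\label{rigidity}
The function $K$ has mean zero. If $\sigma=0$, then $\theta$ is smooth.
\end{lem}

\begin{proof}
We have $K\mu=\theta\wedge\rd\beta_s$. By a partition of unity, it suffices to show that $\int\theta\wedge\rd\eta=0$ for $C^1$-forms $\eta$ with $\eta(X)=0$ and compact support in a flow box. There
$$\theta\wedge\rd\eta=\rd z\wedge\rd_w\eta+A\wedge\rd z\wedge\partial_z\eta.$$
Both terms integrate to zero, the second because $A$ does not depend on $z$.

If $\sigma=0$, then $K$ is a coboundary and its ergodic integrals are bounded, see \cite{ratner,pp}. By Proposition \ref{curvature}, $b$ is bounded. By \eqref{zygmund}, the mollifications of $\rd A$ are then uniformly bounded. Hence $\rd\theta=h\Omega$ for an invariant function $h\in L^\infty(M)$, and $h$ is constant by ergodicity.

A continuous $1$-form with smooth differential can be written as $\theta_1+\rd f$, with $\theta_1$ smooth and $f\in C^1(M)$. Here $Xf=1-\theta_1(X)$ is smooth. By the theorem of de la Llave, Marco and Moriy\'on \cite{lmm}, a continuous solution of such an equation for a transitive Anosov flow is smooth. Hence $\theta$ is smooth.
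\end{proof}

The next proposition says that no square is nearly integrable, even when its curvature happens to vanish. It provides the cutoff responsible for the factor $\log\log\lambda$.

\begin{prop}
\label{uni}
If $\sigma>0$, then $A$ is uniformly nonintegrable in every small volume box.
\end{prop}

\begin{proof}
By the central limit theorem \cite{ratner}, there are orbit segments on which the integral of $K$ is arbitrarily large, with either sign. By transitivity and shadowing, they can be closed up with a bounded change in the integral. We thus find closed orbits $p_+$ and $p_-$ on which $K$ has positive and negative integral, respectively.

Suppose that there are squares $S_i$ of side $r_i$ with $r_i^{-2}d_2(S_i)\to0$. Fix $\rho\in(0,1)$. Below, all constants are independent of $i$ and $\rho$. Each point of $S_i$ lies in a square $S'\subseteq S_i$ of side $\rho r_i$, and $d_2(S')\leq d_2(S_i)$. By \eqref{bbound} and Proposition \ref{curvature},
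\begin{equation}
\label{bounded}
|B(y,\rho r_i)|\leq C\quad\mbox{for all $y\in S_i\times I$, once $i\geq i(\rho)$}.
\end{equation}

Let $x_i$ be the centre of $S_i\times I$. Let $\Gamma_i\subseteq S_i\times I$ be a strong unstable arc through $x_i$ of length $cr_i$, and put $t_i:=T_+(x_i,r_i)$. The arc $\varphi_{t_i}\Gamma_i$ has length comparable to $1$. For $y,y'\in\Gamma_i$ and all $t\leq t_i$, the distance between $\varphi_ty$ and $\varphi_ty'$ is $O(\e^{-c(t_i-t)})$. As $K$, $c^s$ and $c^u$ are H\"older continuous, it follows that:
\begin{itemize}
\item the times $T_-(y,\rho r_i)$, $y\in\Gamma_i$, agree up to $O(1)$;
\item the integrals $\int_{-T_-(y,\rho r_i)}^{t_i}K(\varphi_ty)\,\rd t$ agree up to $O(1)$;
\item $T_+(y,\rho r_i)-t_i\geq c\log(1/\rho)-C$.
\end{itemize}

The weak stable manifolds of $p_+$ and $p_-$ are dense. By compactness and local product structure, a fixed compact part of each meets every unstable arc whose length is bounded below by a given constant. Choose $y_\pm\in\Gamma_i$ with $\varphi_{t_i}y_\pm$ in these compact parts. Then
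$$\pm\int_{t_i}^{t_i+T}K(\varphi_ty_\pm)\,\rd t\geq cT-C\quad\mbox{for all $T\geq0$}.$$
Hence $B(y_+,\rho r_i)-B(y_-,\rho r_i)\geq c\log(1/\rho)-C$. For small $\rho$ this contradicts \eqref{bounded}.
\end{proof}

\section{The distribution of the curvature}
\label{sec:clt}

The Weyl law depends on the law of $B(\cdot,r)$ down to values of order $1$, while its standard deviation tends to infinity. We therefore need a central limit theorem with the optimal error, for ergodic integrals stopped at $T_\pm$. Assume that $\sigma>0$, and put
$$\gamma:=\frac{\sigma^2}{\chi},\qquad\ell:=\log(1/r),\qquad\kappa(r):=\frac{\log\ell}{\sqrt{4\pi\gamma\ell}}.$$

\begin{prop}
\label{law}
As $r\to0$ we have $\int_M(1+|B(x,r)|)^{-2}\rd\mu=O(\ell^{-1/2})$, and
$$\frac{1}{\kappa(r)}\int_M\frac{f(x)}{1+|B(x,r)|}\,\rd\mu(x)\to\int_Mf\,\rd\mu\quad\mbox{for all $f\in C(M)$}.$$
\end{prop}

\subsection{A Berry--Esseen estimate for stopped sums}

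We use the spectral method of Nagaev and Guivarc'h--Hardy \cite{gh}, together with a smoothing of the stopping level. Let $\tau$ be a mixing one-sided subshift of finite type, and let $\Pb$ be the Gibbs measure of a H\"older potential. Let $k$ and $c>0$ be real H\"older functions, with Birkhoff sums $k_n$ and $c_n$. Suppose that $k$ has mean zero and asymptotic variance $\gamma\bar c>0$, where $\bar c:=\int c\,\rd\Pb$. For $\ell\geq0$ define $Z_\ell:=k_n$ on the set where $c_n\leq\ell<c_{n+1}$.

\begin{lem}
\label{berry}
Let $f$ be a H\"older probability density. Under $f\Pb$, the distribution function of $Z_\ell$ differs uniformly by $O(\ell^{-1/2})$ from that of the normal law $\mathcal{N}(0,\gamma\ell)$.
\end{lem}

\begin{proof}
Let $\mathcal{L}$ be the transfer operator normalized by $\Pb$, and put $\mathcal{L}_{\xi,s}:=\mathcal{L}(\e^{i\xi k-sc}\,\cdot\,)$. We recall from \cite[Chapters 2 and 4]{pp} that $\mathcal{L}$ has a spectral gap on H\"older functions. For $(\xi,s)$ near $0$, the operator $\mathcal{L}_{\xi,s}$ has a simple leading eigenvalue $\Lambda(\xi,s)$. It is analytic, the rest of the spectrum stays in a disc of radius less than $1$, and
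$$\log\Lambda(\xi,s)=-\bar cs-\tfrac12\gamma\bar c\,\xi^2+O(|\xi|^3+|\xi s|+|s|^2).$$
Hence $1-\Lambda(\xi,\cdot)$ has exactly one zero near $0$. It is simple and equals $s(\xi)=-\frac12\gamma\xi^2+O(|\xi|^3)$. Choose $\xi_0>0$ small enough that $\mathrm{Re}\,s(\xi)\leq-\frac14\gamma\xi^2$ for real $|\xi|\leq\xi_0$.

Put $u_\xi(\ell):=\int\e^{i\xi Z_\ell}f\,\rd\Pb$ and $h_s:=\int_0^c\e^{-st}\rd t$. For small $s$ with $\mathrm{Re}\,s>0$,
$$\int_0^\infty\e^{-s\ell}u_\xi(\ell)\,\rd\ell=\sum_{n\geq0}\int\e^{i\xi k_n-sc_n}(h_s\circ\tau^n)f\,\rd\Pb=\int h_s\,(1-\mathcal{L}_{\xi,s})^{-1}f\,\rd\Pb.$$
After shrinking $\xi_0$, the right hand side is $p(\xi)/(s-s(\xi))$ plus a function that is holomorphic and uniformly bounded on a fixed disc $|s|<2s_0$. The residue is $p(\xi)=1+O(|\xi|)$. Thus the bounded function
$$w_\xi(\ell):=\big(u_\xi(\ell)-p(\xi)\e^{s(\xi)\ell}\big)1_{\ell\geq0}$$
has a Fourier transform that is smooth on $[-s_0,s_0]$, uniformly in $\xi$.

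Let $\phi$ be a probability density in the Schwartz class with $\hat\phi$ supported in $[-s_0,s_0]$. Two integrations by parts give $(w_\xi*\phi)(\ell)=O(\ell^{-2})$. Let $U$ be an independent random variable with density $\phi$, and put $\tilde Z:=Z_{\max(\ell-U,0)}$. Then
$$\E\,\e^{i\xi\tilde Z}=p(\xi)\,\E\big[\e^{s(\xi)(\ell-U)};\,|U|\leq\ell/2\big]+O(\ell^{-2}).$$
Consequently, for $|\xi|\leq\xi_0$,
$$\big|\E\,\e^{i\xi\tilde Z}-\e^{-\gamma\ell\xi^2/2}\big|\lesssim(|\xi|+\ell|\xi|^3)\,\e^{-\gamma\ell\xi^2/8}+\ell^{-2}.$$
For $|\xi|\leq\ell^{-2}$ we use instead the bound $O(\ell|\xi|)$, which follows from $\E|\tilde Z|\lesssim\ell$. Esseen's smoothing inequality \cite[XVI.3]{feller} bounds the distance between the distribution functions by a constant times
$$\int_{-\xi_0}^{\xi_0}\big|\E\,\e^{i\xi\tilde Z}-\e^{-\gamma\ell\xi^2/2}\big|\frac{\rd\xi}{|\xi|}+\frac{1}{\xi_0\sqrt{\gamma\ell}}=O(\ell^{-1/2}).$$
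This proves the lemma for $\tilde Z$.

It remains to remove $U$. We have $|Z_\ell-\tilde Z|\leq C(1+|U|)$, and $U$ is independent of $Z_\ell$. Restricting to the event $|U|\leq1$ shows that $Z_\ell$ lies in any given unit interval with probability $O(\ell^{-1/2})$. The distribution functions of $Z_\ell$ and $\tilde Z$ at a point $y$ differ by at most the probability that $|Z_\ell-y|\leq C(1+|U|)$. This probability is $O(\ell^{-1/2}\,\E(1+|U|))$.
\end{proof}

\subsection{Past and future}

\begin{proof}[Proof of Proposition \ref{law}]
By \cite{bowen,br}, the flow is a H\"older factor, through a map $\pi$, of the suspension of a mixing two-sided subshift of finite type with H\"older roof $R$. The measure $\mu$ is the image of the normalization of $\Pb\times\rd t$, where $\Pb$ is a Gibbs measure.

Let $k$ and $c$ be the integrals of $K$ and $c^u$ over one return. Then $k$ has mean zero and asymptotic variance $\sigma^2\int R\,\rd\Pb$, while $\bar c=\chi\int R\,\rd\Pb$. The ratio of these two numbers is $\gamma$.

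By Sinai's lemma \cite[Proposition 1.2]{pp}, $k$ and $c$ are cohomologous to H\"older functions of the future $(\omega_j)_{j\geq0}$. Replacing $c$ by a long Birkhoff average, we may assume that it is positive. The same applies to the inverse shift and the past $(\omega_j)_{j\leq0}$. Let $Z_\ell^+$ and $Z_\ell^-$ be the resulting stopped sums. Since $G_t\asymp1$, we have $\int_{-T_-}^0c^u(\varphi_tx)\,\rd t=\ell+O(1)$. A bounded change of the stopping level changes a stopped sum by a bounded amount. Therefore
\begin{equation}
\label{split}
B(\pi(\omega,t),r)=Z_\ell^+(\omega)+Z_\ell^-(\omega)+O(1),\quad0\leq t\leq R(\omega).
\end{equation}

Condition $\Pb$ on a cylinder $\mathcal{C}$ that fixes $\omega_{-n},\ldots,\omega_n$. The marginals of the future and of the past then have H\"older densities with respect to the one-sided Gibbs measures. By the local product structure of Gibbs measures, the conditioned measure is within a factor $\e^{\pm\epsilon_n}$ of the product of these marginals, where $\epsilon_n\to0$.

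Under the product measure, $Z_\ell^+$ and $Z_\ell^-$ are independent. By Lemma \ref{berry}, the distribution function of $Z:=Z_\ell^++Z_\ell^-$ is within $O_{\mathcal{C}}(\ell^{-1/2})$ of that of a variable $Z_0$ with law $\mathcal{N}(0,2\gamma\ell)$. Integration by parts gives $\E(1+|Z|)^{-2}=O_{\mathcal{C}}(\ell^{-1/2})$ and
$$\E\frac{1}{1+|Z|}=\E\frac{1}{1+|Z_0|}+O_{\mathcal{C}}(\ell^{-1/2})=\frac{2\log\sqrt\ell}{\sqrt{4\pi\gamma\ell}}+O_{\mathcal{C}}(\ell^{-1/2})\sim\kappa(r).$$
Summing the first estimate over the finitely many cylinders with $n=0$ proves the first assertion.

The bounded error in \eqref{split} changes $(1+|Z|)^{-1}$ by $O((1+|Z|)^{-2})$, whose integral is $o(\kappa(r))$. For $f\in C(M)$, the function $\omega\mapsto\int_0^{R(\omega)}f(\pi(\omega,t))\,\rd t$ is continuous, hence uniformly close to a constant on each long cylinder. Sum over the cylinders, let $r\to0$ and then let $n\to\infty$. This proves the second assertion.
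\end{proof}

\section{The Weyl law and its consequences}
\label{sec:proofs}

We now combine the preceding sections. Put
$$\Psi(\lambda):=\frac{1}{32\sqrt{2\pi\gamma}}\,\frac{\lambda^2\log\log\lambda}{\sqrt{\log\lambda}},$$
and note that $\Psi(\lambda)\sim\frac1{32}\lambda^2\kappa(\lambda^{-1/2})$.

\subsection{Eigenvalue asymptotics}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{rigidity} gives $\sigma>0$. By Propositions \ref{curvature} and \ref{uni}, $A$ is a uniformly nonintegrable Zygmund potential in every small volume box $D\times I$.

For a), we may assume by \eqref{ims} that $u$ is supported in such a box. Expand $u$ in a Fourier series $\sum_\zeta v_\zeta(w)\e^{i\zeta z}$. Proposition \ref{ground} c) gives
$$|\zeta|\,\|v_\zeta\|^2\lesssim\|(\nabla-i\zeta A)v_\zeta\|^2+\|v_\zeta\|^2.$$
Since $A$ is bounded, we also have
$$\|v_\zeta\|_{H^{1/2}}^2\leq\|v_\zeta\|\,\|v_\zeta\|_{H^1}\lesssim\|(\nabla-i\zeta A)v_\zeta\|^2+(1+|\zeta|)\|v_\zeta\|^2.$$
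Summing both estimates over $\zeta$ proves a).

For b), take a grid of mesh $r$ in $D$. By Proposition \ref{curvature} and the first assertion of Proposition \ref{law},
$$|I|\sum_S\frac{r^2}{1+|b(S)|}=\int_{D\times I}\frac{\rd\mu}{1+|B(x,r)|}+O(\ell^{-1/2}).$$
The box has boundary of measure zero, so the second assertion shows that this is asymptotic to $|I||D|\kappa(r)$. By the first assertion and Chebyshev's inequality, the squares with $|b(S)|\leq b_0$ have total area $O(\ell^{-1/2})=o(\kappa(r))$. Proposition \ref{boxweyl} therefore gives $N_h(D,\lambda)\sim h|D|\Psi(\lambda)$. Proposition \ref{localization} gives $N(\lambda)\sim\nu(M)\Psi(\lambda)$, which is b).
\end{proof}

\subsection{A Connes type trace formula}

The local Weyl law follows from the global one, because $g$ and $m$ are arbitrary.

\begin{proof}[Proof of Corollary \ref{trace}]
Let $\rho\in C(M)$ be positive. Replacing $(g,m)$ by $(\rho g,\rho m)$ leaves $q$ unchanged and replaces $\nu$ by $\rho^2\nu$. By Theorem \ref{main}, the number $N^\rho(\lambda)$ of positive eigenvalues of $\lambda\rho-\Delta_H$ is asymptotic to $\Psi(\lambda)\int\rho^2\rd\nu$. By monotonicity, $\limsup N^\rho(\lambda)/\Psi(\lambda)\leq\int\rho_+^2\rd\nu$ for every real $\rho\in C(M)$.

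For $\rho>0$, the variational principle gives
$$\sum_{\lambda_k<\lambda}\big(\lambda\langle\rho e_k,e_k\rangle-\lambda_k\big)\leq\tra(\lambda\rho-\Delta_H)_+=\lambda\int_0^{\max\rho}N^{\rho-t}(\lambda)\,\rd t.$$
By Fatou's lemma, the right hand side is at most $\lambda\Psi(\lambda)\big(\frac13\int\rho^3\rd\nu+o(1)\big)$. Take $\rho=1+sf$, with $f$ real and $s$ small. Since $\sum_{\lambda_k<\lambda}(\lambda-\lambda_k)\sim\frac13\lambda\Psi(\lambda)\nu(M)$, we obtain
$$\limsup_{\lambda\to\infty}\frac{s}{\Psi(\lambda)}\sum_{\lambda_k<\lambda}\langle fe_k,e_k\rangle\leq s\int_Mf\,\rd\nu+O(s^2).$$
Letting $s\to0$ from both sides proves \eqref{localweyl}.

Put $T:=(1+\Delta_H)^{-2}$ and let $f\geq0$. We have
$$\int_{3}^\lambda\frac{2\Psi(t)}{t^3}\,\rd t\sim\frac{\sqrt{\log\lambda}\,\log\log\lambda}{8\sqrt{2\pi\gamma}}\sim\frac{\psi(N(\lambda))}{16\sqrt{\pi\gamma}},$$
because $\log N(\lambda)\sim2\log\lambda$. Summation by parts in \eqref{localweyl} therefore gives
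$$\frac{1}{\psi(n)}\sum_{k<n}\langle T^{1/2}fT^{1/2}e_k,e_k\rangle\to\frac{1}{16\sqrt{\pi\gamma}}\int_Mf\,\rd\nu.$$
For $f=1$ this shows that $T\in\mathcal{M}_\psi$ and proves \eqref{connes}. For general $f\geq0$, Ky Fan's inequality shows that $\tra_{\omega,\psi}(fT)=\tra_{\omega,\psi}(T^{1/2}fT^{1/2})$ is at least the right hand side of \eqref{connes}. The same inequality for $\|f\|_\infty-f$ gives equality. The general case follows by linearity.
\end{proof}

\subsection{What the spectrum sees of the flow}

\begin{proof}[Proof of Theorem \ref{hearing}]
Suppose first that the flow preserves a smooth volume. If $H$ is not smooth, Theorem \ref{main} gives c). If $H$ is smooth, ergodicity gives $\rd\theta=h\Omega$ with $h$ constant. For $h\neq0$ the form $\theta$ is contact, and b) follows from \eqref{classical} by comparing $g$ and $m$ with smooth data. For $h=0$ we can choose a flow box in which $A=0$. For a fixed cutoff $\phi$, the functions $\phi(w)f(z)$ then form an infinite-dimensional space on which $q(u)\leq C\|u\|^2$. This gives a).

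Suppose now that the flow preserves no smooth volume. By \cite{br}, Lebesgue almost every point is forward generic for the equilibrium state $\mu_+$ of $-c^u$, and both $-c^u$ and $c^s$ have pressure zero. The variational principle gives
$$\int c^u\,\rd\mu_+=h(\mu_+)\leq-\int c^s\,\rd\mu_+.$$
Equality would make $\mu_+$ the equilibrium state of $c^s$ as well. Then $c^s+c^u$, and hence the divergence of $X$, would be a coboundary, and \cite{lmm} would provide a smooth invariant volume. The inequality is therefore strict, and $G_t(x)\to0$ exponentially as $t\to\infty$ for almost every $x$. Reversing time gives the same as $t\to-\infty$.

By \eqref{truncation}, $\theta$ is pointwise Lipschitz at almost every point. In a flow box $D\times I$, there are thus a set $E\subseteq D$ of positive measure and a constant $C$ with
$$|A(w)-A(w')|\leq C|w-w'|\quad\mbox{for $w'\in E$, $w\in D$}.$$
In a grid of small mesh $r$, at least $cr^{-2}$ squares $S$ contain a point $w_S\in E$. On each of them consider
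$$u(w,z)=\phi_S(w)\,f\big(z+A(w_S)\cdot(w-w_S)\big).$$
Here $\phi_S$ is a fixed bump function rescaled to $S$. The function $f$ lies in the span of the first $\lfloor r^{-2}\rfloor$ Dirichlet eigenfunctions of a fixed interval in the interior of $I$, extended by zero. These functions $u$ are Lipschitz, hence in the form domain, and
$$Y_ju=(\partial_j\phi_S)f+\phi_S\,\big(A_j(w_S)-A_j(w)\big)f'.$$
Since $\|f'\|\lesssim r^{-2}\|f\|$, we get $q(u)\lesssim r^{-2}\|u\|^2$. Functions belonging to different squares have disjoint supports. Hence $N(Cr^{-2})\geq cr^{-4}$ for all small meshes $r$, which proves d).
\end{proof}

\end{document}
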